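\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sk}{\mathbb S^k}
\newcommand{\bd}{\mathbf d}
\newcommand{\bE}{\mathbf E}
\newcommand{\bg}{\bm\gamma}
\newcommand{\D}{\mathsf D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\ep}{\epsilon}

\begin{document}

\title[Boundary controllability of the harmonic map heat flow]{On small-time global boundary controllability of the heat flow of harmonic maps into spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the heat flow of harmonic maps from a bounded domain in $\R^n$, $n\ge1$, into $\Sk$, $k\ge2$, with time-dependent Dirichlet data as the control. We first construct approximate solutions in which a fast front sweeps across an arbitrary state and leaves its image on a great circle. We then correct them to exact solutions by a Carleman estimate for the adjoint system. It follows that every smooth null-homotopic map can be steered to any constant, in any prescribed time, along a smooth solution. No smallness or hemisphere condition is needed. We also obtain small-time global controllability to harmonic maps for the flow on a circle with a localized force.
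\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the control of the heat flow of harmonic maps through its boundary values. Let $\Omega\subset\R^n$, $n\ge1$, be a bounded smooth domain and let $k\ge2$. For $T>0$ put $Q_T=\Omega\times(0,T)$ and $\Gamma_T=\partial\Omega\times(0,T)$. The state is a map $\bd:Q_T\to\Sk\subset\R^{k+1}$ satisfying
\begin{equation}\label{flow}
\partial_t\bd=\Delta\bd+|\nabla\bd|^2\bd\quad\text{in }Q_T,
\end{equation}
together with
\begin{equation}\label{data}
\bd=\mathbf h\ \text{ on }\Gamma_T,\qquad \bd|_{t=0}=\bd_0\ \text{ in }\Omega.
\end{equation}
The control is $\mathbf h:\Gamma_T\to\Sk$. For $k=2$, \eqref{flow} is the director equation of the simplified Ericksen--Leslie system with the fluid at rest, and $\mathbf h$ is the anchoring.

The flow was introduced by Eells--Sampson \cite{ES}, and its Dirichlet problem was studied by Hamilton \cite{H}. Smooth solutions into spheres can blow up in finite time; see Coron--Ghidaglia \cite{CG} for $n\ge3$ and Chang--Ding--Ye \cite{CDY} for $n=2$. For the Ericksen--Leslie system in dimension two, Lin--Lin--Wang \cite{LLW} excluded blow-up for data in a hemisphere. Liu--Wang--Zhang--Zhou \cite{LWZZ} extended this to time-dependent boundary values in a hemisphere, and built on it a theory of optimal boundary control.

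Less is known about exact controllability. Y.~Liu \cite{L} steered maps with values in a hemisphere to constants by external fields, one of which acts on the whole domain. Coron--Xiang \cite{CX} studied the flow on a circle with a force supported in an arc. They proved small-time local controllability, global controllability to harmonic maps in large time, and small-time controllability between homotopic harmonic maps. This leaves open whether an \emph{arbitrary} state can be controlled in an \emph{arbitrarily short} time. For nonlinear parabolic equations the answer is often negative. The viscous Burgers equation is not small-time globally null controllable even from both ends of an interval \cite{GI}, and there are semilinear heat equations whose blow-up no localized control can prevent \cite{FZ}. We address two questions:
\begin{itemize}
\item[(i)] Is \eqref{flow} globally controllable to constants in arbitrarily small time?
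\item[(ii)] For $n\ge2$, can boundary control keep the solution smooth without a hemisphere condition?
\end{itemize}

We answer both in the affirmative. Theorem \ref{main} implies the following statement.
\begin{quote}
\emph{For every $T>0$, every $P\in\Sk$ and every null-homotopic $\bd_0\in C^\infty(\overline\Omega,\Sk)$, there is a smooth control $\mathbf h$ such that the solution of \eqref{flow}--\eqref{data} is smooth on $\overline\Omega\times[0,T]$ and $\bd(\cdot,T)\equiv P$.}
\end{quote}
The homotopy condition is necessary, and it is automatic if $\Omega$ is a ball. Theorem \ref{circle} settles the small-time problem in the setting of \cite{CX}. To our knowledge both results are new, even for $n=1$.

Our strategy resembles that of \cite{LWZZ}: both confine the image of $\bd$ to a part of the sphere where the nonlinearity is harmless, and study the control through the linearized equation and its adjoint. There the confinement, to a hemisphere, is a hypothesis on the data. Here the control produces it, and the image is driven onto a great circle. If $\bg(\theta)=(\cos\theta,\sin\theta,0,\dots,0)$, then $\bg(\theta)$ solves \eqref{flow} exactly when $\theta$ solves the linear heat equation, which is null controllable in any time.

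To reach the great circle we use the exact solution
\[
\bg\big(e^{c^2t-cx_1}\big),\qquad c\gg1.
\]
It is a front of width $1/c$ moving with speed $c$. It is nearly constant ahead of the front and winds very rapidly behind it. At scale $1/c$ any fixed smooth map is nearly constant, so we try to send this front through the given state. There are three difficulties.
\begin{itemize}
\item[1)] Behind the front the solution is extremely unstable. Normal perturbations see the potential $c^2e^{2c^2t-2cx_1}$, which is exponentially large in $c$.
\item[2)] The plane of the great circle has to follow the given state, so it turns by an amount of order one.
\item[3)] The final state must lie on a great circle exactly.
\end{itemize}
The main observation is that the large potential has a favorable sign in the commutator of a Carleman estimate. As a result the linearized system can be controlled at a cost $e^{Cc}$, where estimates based only on the size of the potential would give a double exponential. In Section 2 we treat 2), and construct approximate solutions whose error is $O(e^{-Nc})$ for every $N$. In Section 3 we treat 1) and 3) by the Carleman estimate. Section 4 contains the controllability theorems.

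Several ideas are borrowed. Linearizing about a large, specially chosen trajectory is Coron's return method \cite{C}. Geodesics are used in \cite{CX} to reduce to the linear heat equation. The duality argument and the weights that are singular in time are those of Fursikov--Imanuvilov \cite{FI}. Solving the heat equation sideways in Gevrey classes is the basis of the flatness approach; see Martin--Rosier--Rouchon \cite{MRR}.

Throughout, $e_0,\dots,e_k$ is the standard basis of $\R^{k+1}$, $\R^k$ is identified with the span of $e_1,\dots,e_k$, and $\Pi$ is the orthogonal projection onto the span of $e_2,\dots,e_k$. We write $(p\wedge q)z=\langle q,z\rangle p-\langle p,z\rangle q$ and $J=e_1\wedge e_0$. Thus $\bg(\theta)=e^{\theta J}e_0$ and $\bg'(\theta)=e^{\theta J}e_1$. Repeated indices are summed, and $B_\rho\subset\R^n$ is the ball of radius $\rho$ about the origin.

\section{Existence of approximate solutions}

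In this section and the next, $\ell\ge4$ and $t_0>0$ are fixed, and $\bd_*$ is a real analytic solution of \eqref{flow} near $\overline B_{\ell+1}\times[-t_0,t_0]$ with $\bd_*(0,0)=e_0$. The parameter $c$ is large, and no constant depends on it. We set
\begin{gather*}
\ep=1/c,\qquad s=ct,\qquad \xi=cx_1-c^2t,\qquad y=(x_2,\dots,x_n),\qquad r=e^{-\xi},\\
s_-=-\log c-2,\qquad s_+=\ell+6,\qquad t_\pm=\ep s_\pm,\qquad Q=B_\ell\times(t_-,t_+).
\end{gather*}
Note that $t_\pm\to0$ as $c\to\infty$.

A \emph{frame} is a map $\bE:\overline Q\to SO(k+1)$, whose columns we denote by $\bar\bd,E_1,\dots,E_k$. It defines antisymmetric $k\times k$ matrices $A_t,A_1,\dots,A_n$, vectors $u_1,\dots,u_n\in\R^k$ and a symmetric matrix $\mathcal R$ by
\[
(A_\alpha)_{il}=\langle E_i,\partial_\alpha E_l\rangle,\qquad (u_j)_i=\langle E_i,\partial_j\bar\bd\rangle,\qquad \mathcal R=\sum_{j=1}^n\big(|u_j|^2I-u_j\otimes u_j\big).
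\]

\begin{theorem}\label{approx}
There is $M>0$ such that for all large $c$ there is a frame $\bE\in C^{1,1}(\overline Q)$, with derivatives of order at most two bounded by $e^{Mc}$, that has the following properties.
\begin{itemize}
\item[(a)] For $s\le s_-+1$ we have $\bar\bd=\bd_*$. For $s\ge s_+-1$ we have $\bar\bd=\bg(\theta)$, where $\theta$ is a smooth solution of the heat equation.
\item[(b)] For every $N$, $\|\partial_t\bar\bd-\Delta\bar\bd-|\nabla\bar\bd|^2\bar\bd\|_{L^\infty(Q)}\le C_Ne^{-Nc}$.
\item[(c)] Almost everywhere in $Q$, and for all $z\in\R^k$,
\begin{gather*}
|A_j|\le Mc^{1/2},\qquad |A_t|+|\partial_jA_j|\le Mc^{3/2},\\
|(\mathcal R-c^2r^2\Pi)z|\le M\big(c^{3/2}|z|+c^2r|\Pi z|\big).
\end{gather*}
\end{itemize}
\end{theorem}

\begin{remark}{\rm
1) Property (c) says that, in the frame $\bE$, the linearization about $\bar\bd$ is a perturbation of $\partial_t-\Delta-c^2r^2\Pi$, the linearization about $\bg(r)$.

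2) No boundary condition is imposed on $\partial B_\ell$, and errors outside $Q$ are irrelevant. We use this freedom repeatedly.}
\end{remark}

\subsection{Moving coordinates and function spaces}

We use $(\xi,s,y)$ as coordinates, so that $x_1=s+\ep\xi$ and $t=\ep s$. In the rest of this section $j$ runs over $2,\dots,n$ and $\alpha$ over $0,2,\dots,n$. Put $\D_0=\ep\partial_s$ and $\D_j=\ep\partial_{x_j}$. Then
\begin{equation}\label{scale}
\partial_{x_1}=c\,\partial_\xi,\qquad \partial_{x_j}=c\,\D_j,\qquad \partial_t=c^2(\D_0-\partial_\xi),
\end{equation}
and
\[
\cH:=\ep^2(\Delta-\partial_t)=\partial_\xi^2+\partial_\xi-\D_0+\D_j\D_j,\qquad \cH r=0.
\]
A map $\bd$ into $\Sk$ solves \eqref{flow} if and only if $\cH\bd$ is parallel to $\bd$.

Fix $\sigma\in(\frac{1000}{1001},1)$, and let
\[
Z=c^{1/1000},\qquad \xi_0=-3\log Z,\qquad I_+=(\xi_0,\infty),\qquad I_-=(-(2\ell+8)c,\ \xi_0).
\]
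Thus $r\le Z^3$ on $I_+$ and $r\ge Z^3$ on $I_-$, and $\xi\in I_-\cup\overline I_+$ on $Q$. Write $L^\infty_\pm=L^\infty(I_\pm)$. Let $L^2_+$ and $H^m_+$ consist of the functions $f$ for which $e^{\frac34(\xi-\xi_0)}f$ lies in $L^2(I_+)$ and $H^m(I_+)$, respectively. The embedding $H^1_+\subset L^\infty_+$ is uniform in $c$.

For a Banach space $Y$ of functions of $\xi$, let $\cW(Y)$ be the space of functions
\[
f=\int_{\R^n}\hat f(\xi,\zeta)e^{i\zeta\cdot(s,y)}\,d\zeta\quad\text{with}\quad \|f\|_{\cW(Y)}=\int_{\R^n}\|\hat f(\cdot,\zeta)\|_Y\,e^{|\zeta|^\sigma}d\zeta<\infty.
\]
For functions independent of $\xi$ we write $\cW$. Since $|\zeta|^\sigma$ is subadditive,
\begin{equation}\label{alg}
\|fg\|_{\cW(Y)}\le\|f\|_{\cW(L^\infty)}\|g\|_{\cW(Y)}\qquad\text{for }Y=L^\infty_\pm,\ L^2_+.
\end{equation}
Holomorphic functions of elements of these spaces are therefore estimated by their Taylor series. The norm of $\cW(L^\infty)$ controls the supremum of every derivative in $(s,y)$.

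Let $\mathbb P$ be the Fourier projection onto $|\zeta|\le cZ$. On its range each $\D_\alpha$ has norm at most $Z$, and
\begin{equation}\label{tail}
\|\partial_{s,y}^m(1-\mathbb P)f\|_{L^\infty}\le C_m(cZ)^me^{-(cZ)^\sigma}\|f\|_{\cW(L^\infty)}.
\end{equation}
Here $(cZ)^\sigma/c\to\infty$ by the choice of $\sigma$. We call a function \emph{negligible} if each of its derivatives is uniformly $O(e^{-Nc})$ for every $N$.

All cut-off functions of $x$, $t$ or $s$ are taken in a Gevrey class of order strictly between $1$ and $1/\sigma$. Multiplication by a compactly supported cut-off function of $s$ is then bounded on $\cW(Y)$.

Next we lift $\bd_*$. Solving $\partial_\rho F_*=(\partial_\rho\bd_*\wedge\bd_*)F_*$ along rays from $(0,0)$, with $F_*(0,0)=I$, gives an analytic map $F_*$ into $SO(k+1)$ with $F_*e_0=\bd_*$. Let $0\le\chi\le1$ be a cut-off function supported in $B_{\ell+1}\times(-t_0,t_0)$ and equal to $1$ on $B_\ell\times(-t_0/2,t_0/2)$. Set $F(x,t)=F_*(\chi x,\chi t)$. Then
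\[
Fe_0=\bd_*\ \text{ on }Q,\qquad F=I\ \text{ for }|x|\ge\ell+1.
\]
Let $\mathcal F$ be the list of the entries of $F^{-1}F_\xi$, $F^{-1}\D_\alpha F$ and $F^{-1}\cH F$.

\begin{lemma}\label{Fsmall}
In $\cW(L^\infty(\R))$ we have $\|\mathcal F\|\le C\ep$ and $\|\D_j(F^{-1}\D_jF)\|\le C\ep^2$.
\end{lemma}

\begin{proof}
Each entry of $\mathcal F$ has the form $\ep g_1+\ep^2g_2$, and the last expression has the form $\ep^2g_3$. The $g_i(x,t)$ are compactly supported Gevrey functions independent of $c$. For such a function $g$, the Fourier transform in $(x,t)$ satisfies $|\hat g(\kappa)|\le Ce^{-|\kappa|^{\sigma'}}$ for some $\sigma'>\sigma$. In the moving coordinates the mode $\kappa=(\kappa_1,\kappa',\kappa_t)$ becomes $e^{i\ep\kappa_1\xi}e^{i\zeta\cdot(s,y)}$, where $\zeta=(\kappa_1+\ep\kappa_t,\kappa')$. Hence $\|g\|\le C\int|\hat g|e^{(2|\kappa|)^\sigma}d\kappa\le C$.
\end{proof}

\subsection{The equations on the two sides of the interface}

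On both sides of $\{\xi=\xi_0\}$ the angle along the great circle is $\theta=r+\vartheta$, and $\vartheta$ will be continuous across the interface.

\emph{Ahead of the interface}, on $I_+$, we use Fermi coordinates. For $w=\Pi w$ set
\begin{equation}\label{Eplus}
\bE^+=Fe^{\theta J}e^{w\wedge e_0},\qquad \bE^+e_0=FU,\qquad U=\cos|w|\,\bg(\theta)+\frac{\sin|w|}{|w|}w.
\end{equation}
With $\partial=(\partial_\xi,\D_2,\dots,\D_n)$ we have
\[
F^{-1}\cH(FU)=\cH U+2(F^{-1}\partial F)\cdot\partial U+(F^{-1}\cH F)U.
\]
In the coordinates $(\theta,w)$, the tangential part of $\cH U$ has the components
\[
\cH\theta+O(|w||\partial w||\partial\theta|),\qquad \cH w+|\partial\theta|^2w+O\big(|w|^3|\partial\theta|^2+|w||\partial w|^2\big).
\]
The tangential part of the other two terms is linear in $\mathcal F$, affine in $(\partial\theta,\partial w)$ and periodic in $\theta$. We subtract from it its value at $(\theta,w,\partial\theta,\partial w)=0$. This changes nothing on $Q$, because $Fe_0$ solves \eqref{flow} there. With $X=(\vartheta,w,\partial\vartheta,\partial w)$, the equation for $FU$ on $Q$ becomes
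\begin{equation}\label{ahead}
\cH\vartheta=N_1,\qquad (\cH+r^2)w=N_2,\qquad (N_1,N_2)=N^{(2)}(\xi,X)+\Theta(\xi,X)\mathcal F.
\end{equation}
The functions $N^{(2)}$ and $\Theta$ are holomorphic in $X$ on a complex ball of fixed radius, where
\begin{equation}\label{Nbound}
|N^{(2)}|\le C(1+r)^2|X|^2,\qquad |\Theta|\le C(r+|X|).
\end{equation}

\emph{Behind the interface}, on $I_-$, we use variation of constants along the geodesic flow. Let $F_0(s,y)=F|_{\xi=\xi_0}$. For $a\in\mathfrak{so}(k+1)$ set
\begin{equation}\label{Eminus}
R=F_0e^a,\qquad \bE^-=Re^{\theta J},\qquad B_\alpha=R^{-1}\D_\alpha R.
\end{equation}
Writing $\bg,\bg'$ for $\bg(\theta),\bg'(\theta)$, define
\begin{gather*}
\mathbf b=(\D_jB_j+B_jB_j-B_0)\bg+2(\D_j\vartheta)B_j\bg',\qquad p=-\frac{\Pi\mathbf b}{\theta_\xi},\\
K=\frac{\operatorname{ad}_a}{1-e^{-\operatorname{ad}_a}}\,(p\wedge\bg').
\end{gather*}

\begin{lemma}\label{behindlem}
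The map $\bE^-e_0=R\bg$ solves \eqref{flow} wherever
\begin{equation}\label{behind}
a_\xi=K,\qquad \cH\vartheta=-\langle\mathbf b,\bg'\rangle.
\end{equation}
Moreover,
\begin{equation}\label{btan}
-\langle\mathbf b,\bg'\rangle=\langle(B_0-\D_jB_j)e_0,e_1\rangle-\langle B_jB_j\bg,\bg'\rangle.
\end{equation}
\end{lemma}

\begin{proof}
The first equation says that $R^{-1}R_\xi=p\wedge\bg'$. Hence
\[
(R\bg)_\xi=\theta_\xi R\bg',\qquad (R\bg)_{\xi\xi}=R(\theta_{\xi\xi}\bg'-\theta_\xi^2\bg+\theta_\xi p).
\]
Adding the derivatives in $(s,y)$ gives
\[
R^{-1}\cH(R\bg)=(\cH\theta)\bg'+\theta_\xi p+\mathbf b-|\partial\theta|^2\bg,
\]
which is parallel to $\bg$ by \eqref{behind}. Finally, every antisymmetric $B$ satisfies $\langle B\bg',\bg'\rangle=0$ and $\langle B\bg,\bg'\rangle=\langle Be_0,e_1\rangle$. This gives \eqref{btan}.
\end{proof}

The point of \eqref{behind} is that it contains no positive power of $r$, and that $K$ carries the integrable factor $1/\theta_\xi\approx-1/r$.

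\emph{On the interface}, let $\mathbf V=U_\xi+F^{-1}F_\xi U$, evaluated at $\xi_0+$. Fix an analytic map $\mathfrak a$ from the orthonormal pairs near $(e_0,e_1)$ to $\mathfrak{so}(k+1)$ such that $\mathfrak a(e_0,e_1)=0$ and $\exp\mathfrak a(v_0,v_1)$ sends $(e_0,e_1)$ to $(v_0,v_1)$. Put
\[
a^0=e^{\theta J}\,\mathfrak a\big(e^{-\theta J}U,\,-e^{-\theta J}\mathbf V/|\mathbf V|\big)\,e^{-\theta J}.
\]
Then $e^{a^0}\bg=U$ and $e^{a^0}\bg'=-\mathbf V/|\mathbf V|$. Consequently the maps $\bE^\pm e_0$ and their first derivatives agree on the interface if
\begin{equation}\label{match}
a(\xi_0)=a^0,\qquad \vartheta_\xi(\xi_0+)-\vartheta_\xi(\xi_0-)=\theta_\xi(\xi_0+)+|\mathbf V|.
\end{equation}

It remains to build in the passage to a fixed great circle at late times. Let $\eta(s)$ be a cut-off function equal to $1$ for $|s|\le\ell+2$ and to $0$ for $|s|\ge\ell+3$. Let $\chi_0(\xi)$ be smooth, equal to $1$ for $\xi\le-c$ and to $0$ for $\xi\ge-c+1$. Define
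\begin{equation}\label{atilde}
\tilde a(\xi)=a^0-\int_\xi^{\xi_0}K\,d\xi'-\chi_0(\xi)\big(1-\eta(s)\big)\Big(a^0-\int_{-c}^{\xi_0}K\,d\xi'\Big).
\end{equation}
At points of $Q$ where $\chi_0'\neq0$ we have $|s|\le\ell+1$, so $\eta=1$. Therefore $\tilde a(\xi_0)=a^0$, and $\tilde a_\xi=K$ on $Q$.

\subsection{Two linear estimates}

After the Fourier transform, $\cH$ becomes $\partial_\xi^2+\partial_\xi-\mu$, where $\mu=i\ep\zeta_0+\ep^2|\zeta'|^2$ and $\zeta=(\zeta_0,\zeta')$. On the range of $\mathbb P$ we have $\operatorname{Re}\mu\ge0$ and $|\mu|\le2Z^2$.

\begin{lemma}\label{lin1}
For such $\mu$ there is a solution of
\[
\vartheta''+\vartheta'-\mu\vartheta=q_+\mathbf 1_{I_+}+q_0\delta_{\xi_0}+q_-\mathbf 1_{I_-},
\]
depending linearly on $(q_+,q_0,q_-)$, such that
\begin{align*}
\|\vartheta\|_{H^2_+}&\le CZ^2\big(\|q_+\|_{L^2_+}+|q_0|+\|q_-\|_{L^\infty_-}\big),\\
\|\vartheta\|_{L^\infty_-}+\|\vartheta'\|_{L^\infty_-}&\le C\big(\|q_+\|_{L^2_+}+|q_0|+c\|q_-\|_{L^\infty_-}\big).
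\end{align*}
\end{lemma}

\begin{proof}
Let $\nu=(\frac14+\mu)^{1/2}$, so that $\operatorname{Re}\nu\ge\frac12$. Convolve with the fundamental solution $G(\xi)=-(2\nu)^{-1}e^{-\xi/2-\nu|\xi|}$. Both $|G|$ and $|G'|$ are at most $\min\{1,e^{-\xi}\}$. Since $L^2_+\subset L^1$ and $|I_-|\le Cc$, this gives the second estimate. Since $e^{3\xi/4}\min\{1,e^{-\xi}\}$ is integrable, it also gives the first estimate in $H^1_+$. The equation then bounds $\vartheta''$.
\end{proof}

\begin{lemma}\label{lin2}
For such $\mu$ there is a linear map $f\mapsto w$ with
\[
w''+w'+(r^2-\mu)w=f\ \text{ on }I_+,\qquad \|w\|_{H^2_+}\le CZ^6\|f\|_{L^2_+}.
\]
\end{lemma}

\begin{proof}
Conjugation by the weight turns the operator into $P=S+A$ on $L^2(I_+)$, where
\[
S=\partial_\xi^2+r^2-\tfrac3{16}-\operatorname{Re}\mu,\qquad A=-\tfrac12\partial_\xi-i\operatorname{Im}\mu.
\]
For $z\in H^2_0(I_+)$ we have $P^*z=Sz-Az$, and
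\[
-2\operatorname{Re}\langle Sz,Az\rangle=\frac12\int r^2(|z|^2)'=\int r^2|z|^2.
\]
Thus $\|Sz\|^2+\|rz\|^2\le\|P^*z\|^2$. Also $\frac3{16}\|z\|^2\le\|Sz\|\|z\|+\|rz\|^2$. Hence $\|z\|\le C\|P^*z\|$, with $C$ absolute.

Given $g\in L^2$, the Lax--Milgram theorem provides $z\in H^2_0$ such that $m=P^*z$ satisfies $Pm=g$ and $\|m\|\le C\|g\|$. Since $r^2+|\mu|\le CZ^6$, the equation bounds $m$ in $H^2$.
\end{proof}

Both solution operators depend continuously on $\mu$ and are compatible with complex conjugation. They therefore act on the range of $\mathbb P$ in the corresponding spaces $\cW(Y)$, with the same bounds, and they preserve real functions.

\subsection{The truncated system}

Write $a_{10}=\langle ae_0,e_1\rangle$. Let $\mathfrak X$ be the complex Banach space of tuples
\[
\mathbf x=(q_+,f,q_0,q_-,a)\in\cW(L^2_+)\times\cW(L^2_+)\times\cW\times\cW(L^\infty_-)\times\cW(L^\infty_-)
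\]
with $\mathbb P\mathbf x=\mathbf x$, $f=\Pi f$ and $a$ antisymmetric. Its norm is
\[
\|\mathbf x\|=\ep^{-0.9}\big(\|q_+\|+\|f\|+\|q_0\|\big)+\ep^{-1.2}\|q_-\|+\ep^{-0.8}\|a\|+\ep^{-1.4}\|a_{10}\|.
\]
Put $q_*=\langle F_0^{-1}(\D_0F_0)e_0,e_1\rangle$, so that $\|q_*\|_{\cW}\le C\ep$. Given $\mathbf x$, define $\vartheta$ by Lemma \ref{lin1} with the sources $(q_+,q_0,q_-+\mathbb Pq_*)$, and define $w$ by Lemma \ref{lin2} with the source $f$. Then set
\begin{equation}\label{Psi}
\Psi(\mathbf x)=\mathbb P\Big(N_1,\ N_2,\ \theta_\xi(\xi_0+)+|\mathbf V|,\ -\langle\mathbf b,\bg'\rangle-q_*,\ \tilde a\Big).
\end{equation}
For complex $\mathbf x$, inner products and $|\mathbf V|$ are extended holomorphically.

\begin{lemma}\label{fixed}
For large $c$, $\Psi$ has a real fixed point with $\|\mathbf x\|\le1$.
\end{lemma}

\begin{proof}
Let $\|\mathbf x\|\le1$. All norms below are those of the relevant spaces $\cW(Y)$. By Lemmas \ref{lin1} and \ref{lin2},
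\begin{equation}\label{Xb}
\|X\|_{\cW(H^1_+)}\le CZ^7\ep^{0.9}\le\ep^{0.89},\qquad \|\vartheta\|_{\cW(L^\infty_-)}+\|\vartheta_\xi\|_{\cW(L^\infty_-)}\le C.
\end{equation}

\emph{Ahead.} By \eqref{alg}, \eqref{Nbound}, Lemma \ref{Fsmall} and $\|r\|_{L^2_+}\le CZ^3$,
\[
\|(N_1,N_2)\|\le C(Z^6\ep^{1.78}+Z^3\ep)=o(\ep^{0.9}).
\]

\emph{On the interface.} Here $r=Z^3$, and \eqref{Eplus} gives
\[
e^{-\theta J}\mathbf V=\theta_\xi\cos|w|\,e_1+\partial_\xi(\cos|w|)\,e_0+\partial_\xi\Big(\frac{\sin|w|}{|w|}w\Big)+O(\ep).
\]
Hence
\[
\big\|\theta_\xi(\xi_0+)+|\mathbf V|\big\|\le C(Z^3\ep^{1.78}+\ep)=o(\ep^{0.9}),\qquad \|a^0\|\le C\ep^{0.89}.
\]
Since $\langle e^{a^0}\bg,\bg'\rangle=\langle U,\bg'\rangle=0$, the entry $a^0_{10}=\langle a^0\bg,\bg'\rangle$ is quadratic in $a^0$. So $\|a^0_{10}\|\le C\ep^{1.78}$.

\emph{Behind.} By \eqref{Xb}, multiplication by $e^{\theta J}=e^{rJ}e^{\vartheta J}$ and by $r/\theta_\xi=-(1-\vartheta_\xi/r)^{-1}$ is bounded, and $\|\D_j\vartheta\|\le CZ$. Expanding $e^a$ and using Lemma \ref{Fsmall},
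\[
B_\alpha=F_0^{-1}\D_\alpha F_0+\D_\alpha a+O(Z\ep^{1.6}),\qquad \D_jB_j=\D_j\D_ja+O(Z^2\ep^{1.6}).
\]
Thus \eqref{btan} gives
\[
-\langle\mathbf b,\bg'\rangle-q_*=(\D_0-\D_j\D_j)a_{10}+O(Z^2\ep^{1.6})=O(Z^2\ep^{1.4})=o(\ep^{1.2}).
\]
We also get $\|\mathbf b\|\le CZ^2\ep^{0.8}$, and hence $\|rK\|\le CZ^2\ep^{0.8}$. As $(p\wedge\bg')_{10}=0$, we have $\|rK_{10}\|\le CZ^2\ep^{1.6}$. Now $\int_{I_-}r^{-1}d\xi\le Z^{-3}$, so \eqref{atilde} yields
\[
\|\tilde a\|\le C(\ep^{0.89}+Z^{-1}\ep^{0.8})=o(\ep^{0.8}),\qquad \|\tilde a_{10}\|\le C\ep^{1.6}=o(\ep^{1.4}).
\]

We have shown that $\Psi$ maps the unit ball of $\mathfrak X$ into a ball of radius $o(1)$. It is holomorphic there, being composed of bounded linear maps and convergent power series. By Cauchy's estimate it is a contraction of the closed ball of radius $\frac12$ into itself. It preserves real tuples, so its fixed point is real.
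\end{proof}

\subsection{Proof of Theorem \ref{approx}}

Let $\vartheta,w,a$ be given by Lemma \ref{fixed}, and let $\bE^\pm$ be defined by \eqref{Eplus} and \eqref{Eminus}.

\emph{Step 1. The errors are negligible.} The Fourier transforms of $\vartheta,w,a$ solve ordinary differential equations in $\xi$. Differentiating these equations repeatedly shows that $\vartheta,w,a$ are smooth up to the interface from each side. It also shows that the $m$-th $\xi$-derivative of each expression in \eqref{Psi} is bounded in $\cW(L^\infty_\pm)$ by $C_me^{C_mc}$. On $I_+$ the $\xi$-derivatives of $\vartheta$ and $w$ are bounded in $\cW(H^1_+)$ by powers of $c$.

By \eqref{tail}, removing $\mathbb P$ causes only negligible errors. So $a-\tilde a$ is negligible, and \eqref{ahead}, \eqref{behind} and \eqref{match} hold on $Q$ up to negligible errors. Consequently $\bE^\pm e_0$ satisfy (b) on their respective sides. Their values and first derivatives on the interface differ by negligible functions.

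\emph{Step 2. The bounds (c).} We claim that on each side
\begin{equation}\label{struct}
\begin{gathered}
\bE^{-1}\partial_\xi\bE=\omega J+\Lambda,\qquad |\omega|\le C(1+r),\qquad |\omega^2-r^2|\le Cr,\\
(1+r)|\Lambda|+|\partial_\xi\Lambda|+|\bE^{-1}\D_\alpha\bE|+|\D_j(\bE^{-1}\D_j\bE)|\le C\ep^{1/2}.
\end{gathered}
\end{equation}
This implies (c). Indeed, the $A$'s are the lower $k\times k$ blocks of the matrices $\bE^{-1}\partial\bE$, to which $J$ does not contribute. So their bounds follow from \eqref{scale}. Also $\ep u_1=\omega e_1+\Lambda e_0$, whence $\ep^2\mathcal R=\omega^2\Pi+O(\ep^{1/2})$.

For $\bE^+$ take $\omega=-r$. By \eqref{Xb} and the equations, $\vartheta$, $w$ and their first two $\xi$-derivatives are $O(\ep^{0.8})$, together with all their derivatives in $(s,y)$. Since $r\le Z^3$, \eqref{struct} follows from \eqref{Eplus} and Lemma \ref{Fsmall}.

For $\bE^-$ take $\omega=\theta_\xi=-r+O(1)$. Then $\Lambda=p\wedge e_1$ up to a negligible error. The functions $a$, $\vartheta$, $\vartheta_\xi$ and, by the equation, $\vartheta_{\xi\xi}$ have bounded derivatives of every order in $(s,y)$. Each $\D_\alpha$ therefore contributes a factor $\ep$ in the supremum norm. Hence $B_\alpha$ and $\mathbf b$ are $O(\ep)$, and $\partial_\xi\mathbf b=O(\ep r)$. This gives $p=O(\ep/r)$ and $p_\xi=O(\ep)$. Finally,
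\[
(\bE^-)^{-1}\D_\alpha\bE^-=e^{-\theta J}B_\alpha e^{\theta J}+(\D_\alpha\vartheta)J
\]
is $O(\ep)$, together with its derivatives in $(s,y)$. This proves \eqref{struct}.

\emph{Step 3. Gluing.} On the interface, $(\bE^+)^{-1}\bE^--I$ and its $\xi$-derivative, computed from the one-sided derivatives of $\bE^\pm$, are $O(Z^3\ep^{0.8})$. The same holds for their derivatives in $(s,y)$. Let $Y$ be the first-order Taylor polynomial in $\xi$, at $\xi_0$, of $\log((\bE^+)^{-1}\bE^-)$. By Step 1, $e^Ye_0-e_0$ and its $\xi$-derivative are negligible at $\xi_0$. Since
\[
e^Ye_0-e_0=\frac{e^Y-I}{Y}\,Ye_0
\]
and $Ye_0$ is affine in $\xi$, the vector $Ye_0$ is negligible on $[\xi_0,\xi_0+1]$.

Let $\chi_1$ be a smooth function equal to $1$ near $0$ and to $0$ on $[1,\infty)$. Define
\[
\bE=\bE^-\ \text{ for }\xi\le\xi_0,\qquad \bE=\bE^+\exp\big(\chi_1(\xi-\xi_0)Y\big)\ \text{ for }\xi\ge\xi_0.
\]
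This frame is $C^1$ and piecewise smooth, hence $C^{1,1}$. Its derivatives of order at most two are bounded by $e^{Cc}$. It still satisfies \eqref{struct}. Its first column has been changed by a negligible amount, so (b) holds. The remaining two steps change $\bE$ itself by negligible amounts, and so preserve (b) and (c).

\emph{Step 4. Early times.} On $Q\cap\{s\le-\log c\}$ we have $\xi\ge c(\log c-\ell)$. Thus $r$ is negligible there, and so are $\vartheta$ and $w$, because of the weight in $H^1_+$. Multiply $(\theta,w)$ by a cut-off function of $s$ that equals $1$ for $s\ge-\log c$ and $0$ for $s\le s_-+1$. Then $\bar\bd=Fe_0=\bd_*$ for $s\le s_-+1$.

\emph{Step 5. Late times.} Consider the set $\Sigma=\{s\ge\ell+3,\ \xi\in I_-,\ \xi\le-c\}$. It contains $B_{\ell+1}\times\{\ell+3\le s\le s_+\}$. On $\Sigma$ we have $F_0=I$, $\eta=0$ and $\chi_0=1$. By \eqref{atilde},
\[
a=-\int_\xi^{-c}K\,d\xi'+\text{negligible}\qquad\text{on }\Sigma.
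\]
Let $[a]_m$ be the supremum over $\Sigma$ of the derivatives of $a$ in $(s,y)$ of order at most $m$. Since $B_\alpha=e^{-a}\D_\alpha e^a$ on $\Sigma$, the corresponding derivatives of $K$ are bounded by $C_me^\xi[a]_{m+2}$. Hence, for all $m$ and $N$,
\[
[a]_m\le C_me^{-c}[a]_{m+2}+C_{m,N}e^{-Nc}.
\]
Every $[a]_m$ is bounded independently of $c$. Iterating $N$ times gives $[a]_m\le C'_{m,N}e^{-Nc}$. The equation for $a$ then gives the same conclusion for the $\xi$-derivatives. So $a$ is negligible on $\Sigma$, and by \eqref{behind} so is $(\partial_t-\Delta)\theta$.

Multiply $a$ by a cut-off function of $s$ that equals $1$ for $s\le\ell+3$ and $0$ for $s\ge\ell+4$. Next take $\chi_2\in C_0^\infty(B_{\ell+1})$ with $\chi_2=1$ on $B_\ell$, and solve
\[
(\partial_t-\Delta)\theta'=\chi_2\,(\partial_t-\Delta)\theta\ \text{ in }\R^n\times\{\ell+3<s\le s_+\},\qquad \theta'|_{s=\ell+3}=0.
\]
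The function $\theta'$ is negligible. Replace $\theta$ by $\theta-\chi_3(s)\theta'$, where $\chi_3=0$ for $s\le\ell+4$ and $\chi_3=1$ for $s\ge\ell+5$. For $s\ge s_+-1$ we now have $\bar\bd=\bg(\theta)$ and $\partial_t\theta=\Delta\theta$ in $B_\ell$. This proves (a). \qed

\section{Exact solutions}

We now remove the error in Theorem \ref{approx}. From here on $j$ runs over $1,\dots,n$.

\begin{theorem}\label{exact}
For all large $c$ there is a weak solution $\bd:B_{\ell-2}\times[t_-,t_+]\to\Sk$ of \eqref{flow}, continuous and with bounded spatial gradient, such that
\[
\bd(\cdot,t_-)=\bd_*(\cdot,t_-),\qquad \bd(\cdot,t_+)=\bg(\theta_+)\ \text{ for some }\theta_+\in C^\infty(\overline B_{\ell-2}).
\]
\end{theorem}

\begin{remark}\label{glue}{\rm
A weak solution of \eqref{flow} with locally bounded spatial gradient is smooth in the interior, by the $L^p$ and Schauder estimates \cite{LSU}. Two continuous solutions of this kind that agree at a common end time together form such a weak solution. Hence they join smoothly.}
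\end{remark}

\subsection{The linearized system and its adjoint}

Let $\bE$ be given by Theorem \ref{approx}. For $v:Q\to\R^k$ with $|v|<1$, put
\begin{equation}\label{chart}
\bd=\sqrt{1-|v|^2}\,\bar\bd+v^iE_i.
\end{equation}
The vector $\partial_t\bd-\Delta\bd-|\nabla\bd|^2\bd$ is orthogonal to $\bd$. It therefore vanishes as soon as it is orthogonal to $E_1,\dots,E_k$. Taking these $k$ components, \eqref{flow} becomes
\begin{equation}\label{veq}
\cL v+\varrho+\mathcal N(x,t,v,\nabla v)=0,\qquad \cL=\partial_t+A_t-(\partial_j+A_j)(\partial_j+A_j)-\mathcal R.
\end{equation}
Here $\varrho$ is the error in Theorem \ref{approx}(b), expressed in the frame. The remainder $\mathcal N$ contains no second derivatives of $v$, because $\langle\bar\bd,E_i\rangle=0$. It vanishes to second order at $(v,\nabla v)=0$, and its second derivatives in $(v,\nabla v)$ are bounded by $e^{Cc}$ when $|v|+|\nabla v|\le\frac12$. The adjoint of $\cL$ is
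\[
\cL^*=-\partial_t-A_t-(\partial_j+A_j)(\partial_j+A_j)-\mathcal R.
\]

Let $\psi(x_1)=\psi_0+(\ell+1)x_1-x_1^2/2$. On $[-\ell,\ell]$ we have $\psi'\ge1$ and $\psi''=-1$. We fix $\psi_0$ so large that $0<\max\psi\le\frac32\min\psi$ on this interval.

Choose a smooth function $\tau_0\ge1$ on $(s_-,s_+)$ that equals $1$ on $[s_-+1,s_+-1]$ and equals $|s-s_\pm|^{-1}$ near $s_\pm$. We can arrange that $|\tau_0'|\le C\tau_0^2$ and $|\tau_0''|\le C\tau_0^3$. For $\lambda\ge1$ set
\[
\tau=\lambda\tau_0(ct),\qquad \varphi=c\,\tau\,\psi(x_1).
\]

\begin{lemma}\label{carleman}
There are $\lambda$ and $C$, independent of $c$, such that every $\phi\in C_0^\infty(Q,\R^k)$ satisfies
\begin{equation}\label{carl}
\int_Qe^{-2\varphi}\big(c^3\tau^3|\phi|^2+c\tau|\nabla\phi|^2+c^4\tau r^2|\Pi\phi|^2\big)\le C\int_Qe^{-2\varphi}|\cL^*\phi|^2.
\end{equation}
\end{lemma}

\begin{proof}
First let $\phi$ be scalar, and let $V$ be either $0$ or $c^2r^2=c^2e^{2c^2t-2cx_1}$. Subscripts $1$ denote derivatives in $x_1$. With $z=e^{-\varphi}\phi$ we have
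\[
e^{-\varphi}(-\partial_t-\Delta-V)\phi=Sz+Az,
\]
where
\[
S=-\Delta-W,\qquad W=\varphi_t+\varphi_1^2+V,\qquad A=-\partial_t-2\varphi_1\partial_1-\varphi_{11}.
\]
Integration by parts, together with $\varphi_{111}=0$, gives
\[
2\int_QSz\,Az=-4\int_Q\varphi_{11}z_1^2-\int_Q(W_t+2\varphi_1W_1)z^2.
\]
The first term is nonnegative. Since $V_t=2c^2V$ and $V_1=-2cV$,
\begin{align*}
-(W_t+2\varphi_1W_1)&=-4\varphi_1^2\varphi_{11}-4\varphi_1\varphi_{1t}-\varphi_{tt}+(4c\varphi_1-2c^2)V\\
&\ge(4-C/\lambda)\,c^3\tau^3+2c^2\tau V.
\end{align*}
This is where the potential helps. For large $\lambda$ we obtain
\[
\int_Q\big(|Sz|^2+c^3\tau^3z^2+c^2\tau Vz^2\big)\le\int_Q|Sz+Az|^2.
\]
Moreover $|W|\le Cc^2\tau^2+V$, so
\[
\int_Qc\tau|\nabla z|^2=\int_Qc\tau\,(z\,Sz+Wz^2)\le C\int_Q\big(|Sz|^2+c^3\tau^3z^2+c\tau Vz^2\big).
\]
Also $e^{-\varphi}|\nabla\phi|\le|\nabla z|+Cc\tau|z|$.

Apply these estimates to the first component of a vector-valued $\phi$ with $V=0$, and to the others with $V=c^2r^2$. This proves \eqref{carl} for $\cL_0^*=-\partial_t-\Delta-c^2r^2\Pi$, with $C$ independent of large $\lambda$. By Theorem \ref{approx}(c),
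\[
|(\cL^*-\cL_0^*)\phi|^2\le C\big(c|\nabla\phi|^2+c^3|\phi|^2+c^4r^2|\Pi\phi|^2\big).
\]
Since $\tau\ge\lambda$, these terms are absorbed by the left side when $\lambda$ is large.
\end{proof}

We fix this $\lambda$, and put
\[
m(t)=c\,\tau\min_{[-\ell,\ell]}\psi,\qquad \|f\|_*=\|e^{3m/2}f\|_{L^\infty(Q)}.
\]
Thus $m\le\varphi\le\frac32m$ on $Q$.

\begin{lemma}\label{solve}
There is a linear map $\mathcal S$ such that, whenever $\|f\|_*<\infty$, the function $v=\mathcal Sf$ lies in $W^{2,1}_{p,\rm loc}(Q)$ for all $p<\infty$, solves $\cL v=f$, and satisfies
\begin{equation}\label{point}
|v|+|\nabla v|\le e^{Cc}e^{-3m/4}\|f\|_*\qquad\text{in }B_{\ell-1}\times(t_-,t_+).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{carl}, the functional $e^{-\varphi}\cL^*\phi\mapsto\int_Qf\cdot\phi$ is well defined, and its norm on $L^2(Q)$ is at most $C\|e^\varphi f\|_{L^2}\le C\|f\|_*$. Represent it by an element $g$ of the closure of its domain. Then $v=e^{-\varphi}g$ depends linearly on $f$, solves $\cL v=f$ in the sense of distributions, and satisfies
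\[
\|e^mv\|_{L^2(Q)}\le C\|f\|_*.
\]

The $A_j$ are Lipschitz, and all lower-order coefficients of $\cL$ are bounded by $e^{Cc}$. Interior regularity \cite{LSU} gives $v\in W^{2,1}_{p,\rm loc}$. Given $(x,t)$ with $|x|<\ell-1$, let $Q'$ be the backward parabolic cylinder at $(x,t)$ of radius $\rho=e^{-C_1c}/\tau(t)$. If $C_1$ is large, then $Q'\subset Q$ and $m$ varies by at most $1$ on $Q'$. After rescaling $Q'$ to unit size, the lower-order coefficients are at most $1$. The interior $L^p$ estimates now give
\[
|v(x,t)|+|\nabla v(x,t)|\le C\rho^{-\frac{n+4}2}\|v\|_{L^2(Q')}+C\|f\|_{L^\infty(Q')}\le C\rho^{-\frac{n+4}2}e^{-m(t)}\|f\|_*.
\]
Since $\tau^{(n+4)/2}\le Ce^{m/4}$, this is \eqref{point}.
\end{proof}

\subsection{Proof of Theorem \ref{exact}}

Take $\chi\in C_0^\infty(B_{\ell-1})$ with $\chi=1$ on $B_{\ell-2}$, and consider the map
\[
f\longmapsto-\varrho-\chi\,\mathcal N(\cdot,\mathcal Sf,\nabla\mathcal Sf).
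\]
By \eqref{point} there is $C_2$, independent of $c$, with the following property. On the ball $\|f\|_*\le e^{-C_2c}$ we have $|\mathcal Sf|+|\nabla\mathcal Sf|\le\frac12$ on the support of $\chi$, and
\[
\big\|\chi\mathcal N(\cdot,\mathcal Sf,\nabla\mathcal Sf)-\chi\mathcal N(\cdot,\mathcal Sf',\nabla\mathcal Sf')\big\|_*\le\tfrac12\|f-f'\|_*.
\]
Here we used that $\mathcal N$ is quadratic and that $(e^{-3m/4})^2=e^{-3m/2}$.

By Theorem \ref{approx}(a), $\varrho$ vanishes unless $s_-+1\le s\le s_+-1$, and there $m\le Cc$. By Theorem \ref{approx}(b), $\|\varrho\|_*\le C_Ne^{Cc-Nc}$ for every $N$. Hence $\|\varrho\|_*\le\frac12e^{-C_2c}$ for large $c$, and the map is a contraction of the ball into itself.

For its fixed point $f$, the function $v=\mathcal Sf$ solves \eqref{veq} in $B_{\ell-2}\times(t_-,t_+)$. Since $m\to\infty$ as $t\to t_\pm$, \eqref{point} shows that $v$ and $\nabla v$ tend uniformly to $0$ at both ends. Thus \eqref{chart} defines a solution of \eqref{flow} that equals $\bar\bd$ at $t=t_\pm$. Theorem \ref{approx}(a) finishes the proof. \qed

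\section{Global controllability}

\subsection{Boundary control}

We can now prove the main result.

\begin{theorem}\label{main}
Let $n\ge1$, $k\ge2$ and $T>0$, and let $\Omega\subset\R^n$ be a bounded smooth domain. Let $\bd_0\in C^\infty(\overline\Omega,\Sk)$ be homotopic to a constant. Let $\bd_1=O\bg(h)$, where $O\in SO(k+1)$ and $h$ is an affine function; in particular, $\bd_1$ may be any constant. Then there is a solution $\bd\in C^\infty(\overline\Omega\times[0,T],\Sk)$ of \eqref{flow} with
\[
\bd(\cdot,0)=\bd_0,\qquad \bd(\cdot,T)=\bd_1.
\]
Its trace $\mathbf h=\bd|_{\Gamma_T}$ is a boundary control that steers $\bd_0$ to $\bd_1$ in time $T$.
\end{theorem}

\begin{remark}{\rm
1) A continuous solution is a homotopy from $\bd_0$ to $\bd_1$. So the hypothesis on $\bd_0$ is necessary.

2) The control acts on all of $\partial\Omega$, and its derivatives are very large. The time it needs for the front is shorter than the life span of the uncontrolled flow, which is why no singularity has time to form.

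3) We make no claim for controls on a part of the boundary when $n\ge2$, for other targets, or for the system coupled to a fluid.}
\end{remark}

We use the null controllability of the heat equation, due to Lebeau--Robbiano \cite{LR} and Fursikov--Imanuvilov \cite{FI}. It states the following. Let $D$ be a bounded smooth domain, $\omega\subset D$ a nonempty open set, $T'>0$ and $z_0\in L^2(D)$. Then there is $g\in L^2(\omega\times(0,T'))$ such that the solution of $\partial_tz-\Delta z=\mathbf 1_\omega g$, with zero Dirichlet data and $z(0)=z_0$, satisfies $z(T')=0$.

\begin{lemma}\label{planar}
Let $\theta_0\in C^\infty(\overline B_{\ell-2})$, let $h$ be affine, and let $O\in SO(k+1)$ and $T'>0$. There is a smooth solution of \eqref{flow} on $\overline B_{\ell-3}\times[0,T']$ that joins $O\bg(\theta_0)$ to $O\bg(h)$.
\end{lemma}

\begin{proof}
Apply the result just quoted with $D=B_{\ell-2}$, with $\omega\Subset B_{\ell-2}\setminus\overline B_{\ell-3}$, and with $z_0=\theta_0-h$. By interior regularity, $z$ is smooth on $\overline B_{\ell-3}\times[0,T']$. There $h+z$ solves the heat equation, so $O\bg(h+z)$ is the required solution.
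\end{proof}

\noindent\textbf{Proof of Theorem \ref{main}.}
Choose $\ell$ with $\overline\Omega\subset B_{\ell-3}$. Since $\bd_0$ is null-homotopic, it extends to a smooth map $\R^n\to\Sk$ that is constant outside a compact set. We regard the extension as a map on a large flat torus containing $\overline B_{\ell+2}$. On this torus the flow has a smooth solution $\bd^{\rm f}$ for $0\le t\le2t_1$, for some $0<t_1<T/4$ \cite{ES}.

This solution is real analytic in $(x,t)$ for $0<t<2t_1$, by the parameter trick of \cite{A,EPS}. Indeed, for $(\beta,b)$ near $(1,0)$, the map $\bd^{\rm f}(x+tb,\beta t)$ solves a semilinear parabolic system whose coefficients are analytic in $(\beta,b)$, with fixed initial data. By the implicit function theorem it depends analytically on $(\beta,b)$.

After a rotation of the target we may assume that $\bd^{\rm f}(0,t_1)=e_0$. Apply Theorem \ref{exact} to $\bd_*(x,t)=\bd^{\rm f}(x,t_1+t)$ with $t_0=t_1/2$, taking $c$ so large that $|t_\pm|<t_0$. We follow $\bd^{\rm f}$ until time $t_1+t_-$, and then the solution of Theorem \ref{exact} until time $t_1+t_+<T/2$. At that time the state on $B_{\ell-2}$ is $\bg(\theta_+)$.

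Divide the remaining time into three parts and apply Lemma \ref{planar} in each. First go from $\bg(\theta_+)$ to the constant $e_0$. Next go from $e_0$ to the constant $Oe_0$, along a great circle through both points. Finally go from $Oe_0$ to $O\bg(h)$. By Remark \ref{glue}, the resulting solution is smooth on $\overline\Omega\times[0,T]$. \qed

\medskip
Continuing the solution by a constant after time $T$, we obtain the answer to question (ii).

\begin{corollary}
Every null-homotopic $\bd_0\in C^\infty(\overline\Omega,\Sk)$ admits smooth boundary values $\mathbf h$ for which \eqref{flow}--\eqref{data} has a smooth solution on $\overline\Omega\times[0,\infty)$. This applies to all smooth data on a ball, including those of \cite{CDY}, which blow up when the boundary values are kept fixed.
\end{corollary}

\subsection{Localized control on a circle}

Let $\mathbb T=\R/2\pi\mathbb Z$ and let $\omega\subset\mathbb T$ be open and nonempty. The control system of \cite{CX} is
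\begin{equation}\label{cx}
\partial_t\bd-\partial_x^2\bd=|\partial_x\bd|^2\bd+\mathbf 1_\omega\big(f-\langle f,\bd\rangle\bd\big)\qquad\text{on }\mathbb T\times(0,T).
\end{equation}

\begin{theorem}\label{circle}
Let $k\ge2$ and $T>0$. For every $\bd_0\in H^1(\mathbb T,\Sk)$ and every harmonic map $\bd_1:\mathbb T\to\Sk$, there is $f\in L^\infty(\mathbb T\times(0,T),\R^{k+1})$ such that the solution of \eqref{cx} with $\bd(0)=\bd_0$ satisfies $\bd(T)=\bd_1$.
\end{theorem}

\begin{proof}
Take $f=0$ on a short interval $(0,t_1)$. In one dimension $H^1$ data are subcritical, so the solution exists there and $\bd(t_1)$ is smooth. The map $\bd_1$ has the form $O\bg(Nx)$ with $N\in\mathbb Z$.

Choose closed arcs $I'$ and $I\ne\mathbb T$ with $\mathbb T\setminus\omega\subset I'\subset\operatorname{int}I$. Theorem \ref{main} gives a smooth solution of \eqref{flow} on $I\times[t_1,T]$ that joins the restrictions of $\bd(t_1)$ and $\bd_1$. We have now prescribed $\bd$ on the set
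\[
(I'\times[t_1,T])\cup(\mathbb T\times\{t_1,T\}),
\]
and it extends smoothly to a neighborhood of this set. The complement is an open rectangle. Since $\Sk$ is simply connected, the prescribed values extend to a smooth map $\bd:\mathbb T\times[t_1,T]\to\Sk$.

On $[t_1,T]$ put $f=\partial_t\bd-\partial_x^2\bd-|\partial_x\bd|^2\bd$. This function is smooth, orthogonal to $\bd$, and zero outside $\omega$. Hence \eqref{cx} holds.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A} S. B. Angenent, \emph{Nonlinear analytic semiflows}, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990), 91--107.

\bibitem{CDY} K.-C. Chang, W.-Y. Ding and R. Ye, \emph{Finite-time blow-up of the heat flow of harmonic maps from surfaces}, J. Differential Geom. 36 (1992), 507--515.

\bibitem{C} J.-M. Coron, \emph{Control and Nonlinearity}, Math. Surveys Monogr. 136, Amer. Math. Soc., 2007.

\bibitem{CG} J.-M. Coron and J.-M. Ghidaglia, \emph{Explosion en temps fini pour le flot des applications harmoniques}, C. R. Acad. Sci. Paris S\'er. I 308 (1989), 339--344.

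\bibitem{CX} J.-M. Coron and S. Xiang, \emph{Global controllability to harmonic maps of the heat flow from a circle to a sphere}, arXiv preprint, 2024.

\bibitem{ES} J. Eells and J. H. Sampson, \emph{Harmonic mappings of Riemannian manifolds}, Amer. J. Math. 86 (1964), 109--160.

\bibitem{EPS} J. Escher, J. Pr\"uss and G. Simonett, \emph{A new approach to the regularity of solutions for parabolic equations}, in Evolution Equations, Lecture Notes in Pure and Appl. Math. 234, Dekker, 2003, 167--190.

\bibitem{FZ} E. Fern\'andez-Cara and E. Zuazua, \emph{Null and approximate controllability for weakly blowing up semilinear heat equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 17 (2000), 583--616.

\bibitem{FI} A. V. Fursikov and O. Yu. Imanuvilov, \emph{Controllability of Evolution Equations}, Lecture Notes Series 34, Seoul National University, 1996.

\bibitem{GI} S. Guerrero and O. Yu. Imanuvilov, \emph{Remarks on global controllability for the Burgers equation with two control forces}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 24 (2007), 897--906.

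\bibitem{H} R. S. Hamilton, \emph{Harmonic Maps of Manifolds with Boundary}, Lecture Notes in Math. 471, Springer, 1975.

\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva, \emph{Linear and Quasilinear Equations of Parabolic Type}, Amer. Math. Soc., 1968.

\bibitem{LR} G. Lebeau and L. Robbiano, \emph{Contr\^ole exact de l'\'equation de la chaleur}, Comm. Partial Differential Equations 20 (1995), 335--356.

\bibitem{LLW} F. Lin, J. Lin and C. Wang, \emph{Liquid crystal flows in two dimensions}, Arch. Ration. Mech. Anal. 197 (2010), 297--336.

\bibitem{LWZZ} Q. Liu, C. Wang, X. Zhang and J. Zhou, \emph{On optimal boundary control of Ericksen-Leslie system in dimension two}, arXiv preprint, 2018.

\bibitem{L} Y. Liu, \emph{Control of harmonic map heat flow with an external field}, arXiv preprint, 2018.

\bibitem{MRR} P. Martin, L. Rosier and P. Rouchon, \emph{Null controllability of the heat equation using flatness}, Automatica 50 (2014), 3067--3076.

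\end{thebibliography}

\end{document}
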